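\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\HSh}{\mathsf{H}_{\mathsf{Sh}}}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}

\title{Non-Black-Box Pseudorandom Generators with\\ Nearly Linear Seed Length from Any One-Way Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known pseudorandom generators built from an arbitrary one-way function on $n$ bits have seed length $\tilde O(n^3)$. We prove that, in the nonuniform model, seed length $O(n^{1+\eps})$ suffices for every constant $\eps>0$, with only a polynomial loss in security. For subexponentially or exponentially hard functions, we obtain seed length $O(n)$ with subexponential or exponential security, respectively.

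The construction is non-black-box: the generator contains circuits that break earlier candidate generators. Its size is therefore an arbitrarily small constant power of its security, and need not be a fixed polynomial in the size of the one-way function.

The key step is a \emph{Generate-or-Flatten Lemma}. Either a function yields a secure generator from few independent copies, or an attack can be used to build a new one-way function, with the same input length, that is much closer to regular. For polynomial security, we prove this using the Enhanced Regularity/Leakage-Simulation Lemma of Hu and Vadhan (2025). For higher security, we use a long randomized iterate.
\end{abstract}

\section{Introduction}

\subsection{Background on Pseudoentropy and Seed Length}

H\aa stad, Impagliazzo, Levin, and Luby~\cite{HILL} showed that every one-way function yields a pseudorandom generator. A main measure of such a construction is its seed length, which determines how long a key must be to inherit the security of the function. A line of work~\cite{Hol,HHR,HRV,VZ} led to the following bound, which has since been improved only by logarithmic factors~\cite{MP}.

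\begin{theorem}[Vadhan and Zheng~\cite{VZ}]\label{thm:vz}
There is a black-box construction of a pseudorandom generator with seed length $\tilde O(n^3)$ from any one-way function on $n$ bits.
\end{theorem}

Say that a primitive has \emph{security} $s$ if no circuit of size $s$ breaks it with probability (or advantage) more than $1/s$. If the function $f$ has security $s$ and the generator must have security $s^{\Omega(1)}$, this approach gives seed length $\tilde O(n^3/\log s)$. That is quadratic even for $s=2^{\Omega(n)}$. Nearly linear seeds were known for regular and weakly regular functions~\cite{HHR,YGLW}. They were also known for exponentially hard functions, if the generator needs only polynomial security~\cite{HHR,HRV}.

The cubic bound arises as follows. The pseudoentropy characterization of~\cite{VZ} shows that the bits of $(f(x),x)$, read in order, appear to have $\Delta\approx\log s$ more bits of entropy than they really do. However, $\log|f^{-1}(f(x))|$ may vary by $\Theta(n)$ as $x$ varies. About $(n/\Delta)^2$ independent copies are needed before the gain exceeds these fluctuations, and each copy costs $n$ bits of seed. Chen, G\"o\"os, Vadhan, and Zhang~\cite{CGVZ} showed that black-box flattening of entropy does require quadratically many calls.

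Our starting point is the form that Hu and Vadhan~\cite{HV} gave to pseudoentropy characterizations. In their theorem, one efficient function both simulates a random variable and predicts it, with logarithmic loss essentially bounded by the entropy of the simulation. So a small pseudoentropy gap comes with an accurate and efficient model of the distribution. Known constructions use such a model only in the security proof, to invert $f$, which requires the gap to be below $\log s$. We put the model into the construction, where it is useful as soon as the gap is noticeably below $n$.

\subsection{Our Contributions}

\begin{theorem}[Nearly linear seed length]\label{thm:near}
For every $\eps>0$ and $C\ge1$ there is a constant $K$ such that the following holds for all $n\ge2$. Suppose that $f:\zo^n\to\zo^*$ has a circuit of size at most $\lambda$ and is one-way with security $\lambda^K$. Then for some $T\in[\lambda,\lambda^K]$ there is a pseudorandom generator with
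\[
\text{seed length at most } K n^{1+\eps},\qquad \text{size at most } T,\qquad \text{and security } T^C .
\]
\end{theorem}

Taking $\lambda=\poly(n)$ gives a polynomial-size generator. If $f$ has security $s$ and size at most $s^{1/K}$, taking $\lambda=\lfloor s^{1/K}\rfloor$ gives a generator with security $s^{\Omega(1)}$. One can always shorten a seed by running a one-way family on shorter inputs, but then one inherits only the security of those inputs. Theorem~\ref{thm:near} uses a single function on a single input length.

With more hardness, the seed becomes linear.

\begin{theorem}[Linear seed length]\label{thm:linear}
Fix $C\ge1$.
\begin{enumerate}
\item Fix $0<\beta<\alpha<1$. For all large $n$, if a function on $n$ bits has size at most $2^{n^\beta}$ and is one-way with security $2^{n^\alpha}$, then for some $T\ge2^{n^\beta}$ there is a pseudorandom generator with seed length $O(n)$, size at most $T$, and security $T^C$.
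\item For every $\alpha\in(0,1]$ there is $\beta>0$ such that the same holds with $2^{\beta n}$ and $2^{\alpha n}$ in place of $2^{n^\beta}$ and $2^{n^\alpha}$.
\end{enumerate}
The constant in $O(n)$ depends on $\alpha$, $\beta$, and $C$.
\end{theorem}

For an asymptotic statement, we separate the security parameter from the input length.

\begin{corollary}\label{cor:asym}
Let $n(\lambda)$ be nondecreasing. Suppose that there are one-way functions with input length $n(\lambda)$, size $\poly(\lambda)$, and security $\lambda^{\omega(1)}$. Then, for $\lambda$ in an infinite set $\Lambda$, there are pseudorandom generators with seed length $n(\lambda)^{1+o(1)}$, size at most $\lambda$, and security $\lambda^{\omega(1)}$. Given any $k(\lambda)\to\infty$, we can make $\Lambda$ meet $[\lambda,\lambda^{k(\lambda)}]$ for all large $\lambda$.
\end{corollary}

Conversely, a pseudorandom generator is a one-way function whose input is the seed. So, up to the restriction to $\Lambda$, the two primitives need the same length to within an exponent of $1+o(1)$. For example, a polynomial-size family with security $2^{n^\alpha}$ gives seed length $(\log\lambda)^{1/\alpha+o(1)}$, where earlier constructions give $(\log\lambda)^{3/\alpha-1+o(1)}$.

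Our results do not subsume Theorem~\ref{thm:vz}, for three reasons.
\begin{itemize}
\item They are nonuniform existence results. The generator may contain attacks on earlier candidates, and we give no efficient way to find these.
\item The size of the generator grows with the security requested. We leave open whether size $\poly(n)$, nearly linear seed length, and security $s^{\Omega(1)}$ can be achieved together when $f$ has polynomial size and $s$ is superpolynomial.
\item Theorems~\ref{thm:near} and~\ref{thm:linear} hold at every large length, for each fixed $C$. The superpolynomial security in Corollary~\ref{cor:asym} holds only infinitely often.
\end{itemize}

\subsection{Generate-or-Flatten Lemma}

Suppose that $F$ is a function on $\zo^n$ with at most $2^a$ images, each with at most $2^b$ preimages. We call $w=a+b-n$ its \emph{width}. Every function has width at most $n$, and a regular function has width $0$.

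\begin{lemma}[Generate-or-Flatten Lemma, informally stated]
Let $F$ be a one-way function on $n$ bits of width $w$, and let $R\ge2$. Either there is a generator with security $S$ and seed length $\tilde O(nR^3)$, or there is a one-way function on $n$ bits of size $\poly(S)$ and width about $w/R$.
\end{lemma}

Take $R=n^{\eps/4}$ and apply the lemma repeatedly. Within $O(1/\eps)$ steps we reach either a generator or a nearly regular one-way function. In the latter case, a classical construction gives a generator with a linear seed.

\subsection{Example: Flattening with a Distinguisher}\label{sec:example}

Suppose that, given $F(u)$, a circuit distinguishes an $r$-bit random hash of $u$ from uniform. Let $\cX$ be the set of inputs $u$ on which its advantage, over the hash key, is noticeable. This set has noticeable density, and we can recognize it by trying many keys. By the Leftover Hash Lemma, it contains at most about $2^r$ preimages of any one image.

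A short list of translates of $\cX$ covers $\zo^n$. This gives an efficient map $\iota:\zo^n\to\cX$ with small fibers. Then $F\circ\iota$ is still one-way, has no more images than $F$, and has fibers of size about $2^r$ at most. If $r$ is well below $b$, the attack has reduced the width.

\paragraph{Related ideas.}
Repeatedly building a hypothetical algorithm into the next instance is the idea behind the exponential amplification lemma of Paturi and Pudl\'ak~\cite{PP}. It also underlies the nonconstructive transformation of multi-collision resistance into collision resistance by Rothblum and Vasudevan~\cite{RV}. Passing through growing size bounds until a potential stops falling is a standard regularity argument; see~\cite{DT} for a complexity-theoretic version. Our contribution is to show that width can serve as the potential, with no growth in the input length.

\section{Technical Overview}

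\subsection{Notation}

Logarithms are base $2$, and $x_+=\max\{x,0\}$. We write $U$ for a uniform element of $\zo^n$ and $U_r$ for an independent uniform $r$-bit string. Circuits have fan-in two, and their size counts input and output wires. An attack may be randomized, since its coins can be fixed by averaging. Unless stated otherwise, $O(\cdot)$ and $\poly(\cdot)$ hide absolute constants.

Two random variables are \emph{$s$-indistinguishable} if every circuit of size at most $s$ has advantage at most $1/s$ in telling them apart. A \emph{generator} is a map $G:\zo^m\to\zo^{m'}$ with $m'>m$. It is \emph{$s$-secure} if $G(U_m)$ and $U_{m'}$ are $s$-indistinguishable. A function $f$ is \emph{$s$-one-way} if every circuit of size at most $s$ finds a preimage of $f(U)$ with probability at most $1/s$.

Our intermediate functions are well behaved only outside a small set of inputs, which need not be efficiently recognizable.

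\begin{definition}
A \emph{pair} $(F,\Omega)$ consists of a function $F:\zo^n\to\zo^{2n}$ and a set $\Omega\subseteq\zo^n$. Write $\mu(z)=\Pr[U\in\Omega,\ F(U)=z]$.
\begin{enumerate}
\item The \emph{size} of the pair is the circuit size of $F$, and its \emph{defect} is $\Pr[U\notin\Omega]$.
\item It has \emph{width at most $w$} if there are integers $0\le a,b\le n$ with $a+b-n\le w$ such that
\[
|F(\Omega)|\le2^a\qquad\text{and}\qquad|\Omega\cap F^{-1}(z)|\le2^b\quad\text{for every } z.
\]
\item It is \emph{$h$-hard} if every circuit $A$ of size at most $h$ has \emph{success} at most $1/h$, where the success of $A$ is
\begin{equation}\label{eq:success}
\sum_z\mu(z)\Pr[A(z)\in\Omega\cap F^{-1}(z)]=\sum_{u\in\Omega}\mu(F(u))\Pr[A(F(u))=u].
\end{equation}
\end{enumerate}
\end{definition}

Only preimages in $\Omega$ count as successes. Shrinking $\Omega$ preserves hardness. If the defect is less than $1/2$, then $2^{a+b}\ge|\Omega|>2^{n-1}$, so $a+b\ge n$. Whenever a proof starts from such a pair, we fix $a$ and $b$ and replace $w$ by $a+b-n\in[0,n]$.

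\subsection{Formal Statement of Results}

All the results in the introduction follow from one tradeoff. None of its parameters needs to be constant.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0$ with the following property. Let $2\le R\le n\le\lambda$, $C\ge1$, and $L\ge0$ be integers with $R^L\ge n/\log\lambda$, and put $K=(c_0C)^{L+1}$. Suppose that $f:\zo^n\to\zo^*$ has size at most $\lambda$ and is $\lambda^K$-one-way. Then for some integer $T\in[\lambda,\lambda^K]$ there is a $T^C$-secure generator of size at most $T$ and seed length
\[
O(nCR^3\log n).
\]
If $\log\lambda\ge c_0R\log n$, the seed length is $O(nCR^2)$.
\end{theorem}

\begin{lemma}[Generate-or-Flatten Lemma]\label{lem:gof}
The following holds for every sufficiently large absolute constant $c$. Let $2\le R\le n\le T\le S$ and $\kappa$ be integers with $c\log S\le\kappa\le n$. Let $(F,\Omega)$ be an $h$-hard pair with size at most $T$, width at most $w$, and defect $\xi\le S^{-c}$. Then at least one of the following holds.
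\begin{enumerate}
\item \textup{(Generate)} There is an $S$-secure generator of size at most $T^c$ and seed length $O(nR^2\log S)$. If $\log T\ge cR\log n$, its seed length is $O(nR^2\log S/\log T)$.
\item \textup{(Flatten)} There is a $(2^{-2\kappa}h)$-hard pair with size at most $S^c$, width at most $w/R+100\kappa$, and defect at most $S^c(\xi+2^{-\kappa})$.
\end{enumerate}
\end{lemma}

\subsection{Proof Idea: Comparing the Pseudoentropy Gap with the Width}

Suppose that $F$ has width $w$. We write down a hash of $F(U)$ followed by a hash of $U$. All but $O(w+\kappa)$ of these bits are statistically close to uniform given the earlier bits. We simulate each remaining bit using the lemma of~\cite{HV}, and compare the total pseudoentropy with $n+g$, where $g\approx w/R$.

If the total is larger, the gap is within a factor $O(R)$ of the fluctuations. The column-by-column extraction of Haitner, Reingold, and Vadhan~\cite{HRV} then needs only $O(R^2\log S)$ copies. If the total is smaller, the simulators give efficiently computable code lengths for $F(u)$ and for $u$ given $F(u)$. These sum to at most about $n+g$ on a dense set of inputs. Restricting $F$ to a set on which both lengths are constant reduces the width to about $g$.

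The factor $\log S$ is too expensive when $S$ is subexponential. In that regime we can instead afford a very long randomized iterate of $F$. The probability of an output of the iterate is governed by the heaviest image on its trajectory. For a suitable number of steps, the logarithm of this probability lies in a window of length $O(g)$, except with probability $T^{-\Omega(1/R)}$. Far fewer copies then suffice, and we apply the argument of Section~\ref{sec:example} to the iterate.

\section{Preliminaries}

\subsection{Hashing}

A \emph{random hash function} $H:\zo^m\to\zo^r$ is an affine map over $\mathbb F_2$ with a uniform Toeplitz matrix and a uniform shift, drawn independently of everything else. It is pairwise independent, is described by $O(m+r)$ uniform bits, and can be evaluated in size $\poly(m+r)$. Any prefix of its output is again a random hash function.

\begin{lemma}[Leftover Hash Lemma~\cite{HILL,DORS}]\label{lem:lhl}
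Let $X,Z$ be jointly distributed. Let $\cE$ be an event with $\Pr[\cE]\ge1-\delta$ and $\sum_z\max_x\Pr[X=x,Z=z,\cE]\le2^{-k}$. For a random hash function $H$ with $r$ output bits, $(Z,H,H(X))$ is within statistical distance $\delta+2^{(r-k)/2}$ of $(Z,H,U_r)$.
\end{lemma}

This is the usual statement for average min-entropy, applied after conditioning on $\cE$. We record two standard consequences.

\begin{corollary}\label{cor:list}
For every test $D$ and every $\gamma>0$, at most $2^r/\gamma^2$ strings $x$ satisfy
\[
\Pr[D(H,H(x))=1]-\Pr[D(H,U_r)=1]\ge\gamma.
\]
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:lhl} to the uniform distribution on these strings.
\end{proof}

\begin{corollary}\label{cor:bulk}
Let $(F,\Omega)$ be a pair with parameters $a,b$ and defect $\xi$, and let $\kappa\ge1$ be an integer. Let $H_1,H_2$ be random hash functions with output lengths
\begin{equation}\label{eq:bulk}
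r_1=(n-b-2\kappa)_+,\qquad r_2=(n-a-2\kappa)_+.
\end{equation}
Then $(H_1,H_1(F(U)))$ is within distance $\xi+2^{-\kappa}$ of $(H_1,U_{r_1})$. Likewise, $(F(U),H_2,H_2(U))$ is within distance $\xi+2^{-\kappa}$ of $(F(U),H_2,U_{r_2})$.
\end{corollary}
\begin{proof}
Use Lemma~\ref{lem:lhl} with $\cE=\{U\in\Omega\}$. We have $\max_z\mu(z)\le2^{b-n}$ and
\[
\sum_z\max_u\Pr[U=u,F(U)=z,\cE]=2^{-n}|F(\Omega)|\le2^{a-n}.\qedhere
\]
\end{proof}

\begin{lemma}[Goldreich and Levin~\cite{GL}; see {\cite[Section 2.5]{Gol}}]\label{lem:gl}
Let $X\in\zo^n$ and $Z$ be jointly distributed, and let $H$ be a random hash function with $r$ output bits. Suppose that a circuit of size $M$ distinguishes $(Z,H,H(X))$ from $(Z,H,U_r)$ with advantage $\gamma$. Then a circuit of size $M\cdot\poly(n2^r/\gamma)$ computes $X$ from $Z$ with probability at least $1/\poly(n2^r/\gamma)$.
\end{lemma}

\subsection{Simulators That Are Also Predictors}

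We use the one-bit case of the Enhanced Regularity/Leakage-Simulation Lemma. As noted in~\cite{HV}, this case goes back to the work on outcome indistinguishability~\cite{OI}.

\begin{theorem}[\cite{HV}]\label{thm:hv}
Let $(V,B)$ be distributed on $\zo^m\times\zo$, let $M\ge m$, and let $\eta\in(0,1/2)$. There is a function $\sigma:\zo^m\to[0,1]$ of size $\poly(M/\eta)$, whose values have $O(\log(1/\eta))$ binary digits, with the following property. If $B'$ is $1$ with probability $\sigma(V)$ given $V$, then no circuit of size $M$ distinguishes $(V,B,\sigma(V))$ from $(V,B',\sigma(V))$ with advantage more than $\eta$.
\end{theorem}

The next lemma is a Shannon-entropy instance of the characterization in~\cite{HV}. We derive it in the form that we need. For a function $p$ with values in $(0,1)$, write $p(1|v)=p(v)$ and $p(0|v)=1-p(v)$.

\begin{lemma}\label{lem:sim}
Let $(V,B)$ be distributed on $\zo^m\times\zo$, and let $M\ge\max\{m,2\}$. There is a function $p:\zo^m\to(0,1)$ of size $\poly(M)$, whose values have $O(\log M)$ binary digits, such that the bit $B'\sim p(\cdot|V)$ satisfies:
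\begin{enumerate}
\item $(V,B)$ and $(V,B')$ are $M$-indistinguishable;
\item $\E[-\log p(B|V)]\le\HSh(B'|V)+1/M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a power of two $\eta=\Theta(M^{-2})$ with $\eta\le1/4$ and $4\eta\log(1/\eta)\le1/M$. Apply Theorem~\ref{thm:hv} with size bound $M+O(\log(1/\eta))$. Let $p$ be $\sigma$ clipped to $[\eta,1-\eta]$. Since $|p-\sigma|\le\eta$, the advantage in the first item is at most $2\eta\le1/M$.

Put $\psi=\log((1-p)/p)$, so that $|\psi|\le\log(1/\eta)$. Then
\[
\E[-\log p(B|V)]-\HSh(B'|V)=\E[(B-p(V))\psi(V)]\le\E[(B-\sigma(V))\psi(V)]+\eta\log(1/\eta).
\]
The function $\psi$ is monotone in $\sigma$. It is therefore a linear combination of indicators $\mathbf 1[\sigma\ge\theta]$ with total absolute weight at most $3\log(1/\eta)$. The test $B\cdot\mathbf 1[\sigma(V)\ge\theta]$ is within our size bound, so $|\E[(B-\sigma(V))\mathbf 1[\sigma(V)\ge\theta]]|\le\eta$. Hence the right-hand side is at most $4\eta\log(1/\eta)$.
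\end{proof}

\section{Generate-or-Flatten Lemma}

We first show how to restrict a pair to a dense set. We then prove Lemma~\ref{lem:gof} twice, once for each bound on the seed length.

\subsection{Restricting to a Dense Set}

The covering argument below is Lautemann's~\cite{Lau}.

\begin{lemma}[Restriction]\label{lem:restrict}
Let $(F,\Omega)$ be an $h$-hard pair with size at most $M$ and defect $\xi$. Let $\cX\subseteq\zo^n$ have density at least $1/M$ and a membership circuit of size at most $M$. Suppose that $a',b'\ge0$ satisfy
\[
|F(\Omega\cap\cX)|\le2^{a'}\qquad\text{and}\qquad|\Omega\cap\cX\cap F^{-1}(z)|\le2^{b'}\quad\text{for every }z.
\]
Then there is an $(h/\poly(M))$-hard pair with size $\poly(M)$, width at most $a'+b'-n+O(\log M)$, and defect at most $\poly(M)\,\xi$.
\end{lemma}
\begin{proof}
Choose $J=\lceil nM\rceil$ uniform shifts $v_1,\dots,v_J\in\zo^n$. For a fixed $u$, the probability that no $u\oplus v_j$ lies in $\cX$ is at most $\exp(-n)<2^{-n}$. So we can fix shifts that work for every $u$. Let $\iota(u)$ be the first $u\oplus v_j$ that lies in $\cX$. The map $\iota$ has size $\poly(M)$, and each point has at most $J$ preimages under it.

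Take $F'=F\circ\iota$ and $\Omega'=\iota^{-1}(\Omega)$. The defect is at most $J\xi$. We have $F'(\Omega')\subseteq F(\Omega\cap\cX)$, and every fiber of $F'$ has at most $J2^{b'}$ points in $\Omega'$. This gives the bound on the width.

Finally, let $A$ attack $(F',\Omega')$. Suppose that $u\in\Omega'$ and that $A(F'(u))$ is a preimage of $F'(u)$ in $\Omega'$. Then $\iota(u)\in\Omega$, and $\iota\circ A$ finds a preimage of $F(\iota(u))$ in $\Omega$. Thus the success of $\iota\circ A$ against $(F,\Omega)$ is at least $1/J$ times that of $A$, and its size is larger by only $\poly(M)$.
\end{proof}

For the rest of this section, assume the hypotheses of Lemma~\ref{lem:gof} and put
\[
\bar R=6R,\qquad g=\lceil w/\bar R\rceil+10\kappa.
\]
Then
\begin{equation}\label{eq:g}
w\le\bar Rg,\qquad 10\kappa\le g=O(n),\qquad 6g\le w/R+100\kappa.
\end{equation}
So width $6g$ suffices for the second outcome. The constants hidden in $O(\cdot)$ and $\poly(\cdot)$ below do not depend on $c$. By taking $c$ large, we may assume that each quantity written as $\poly(S)$ satisfies
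\begin{equation}\label{eq:small}
\poly(S)\le S^c\le2^\kappa\qquad\text{and}\qquad\poly(S)\cdot(\xi+2^{-\kappa})\le\frac1{10S}.
\end{equation}
Recall also that $R$, $\kappa$, and $\log S$ are at most $n$.

\subsection{Proof via Next-Bit Pseudoentropy}\label{sec:A}

Here we prove Lemma~\ref{lem:gof} with seed length $O(nR^2\log S)$.

\paragraph{Locating the uncertain bits.}
Choose random hash functions $\phi_1:\zo^{2n}\to\zo^{a+\kappa}$ and $\phi_2:\zo^n\to\zo^{b+\kappa}$, and define
\[
Y(u)=\phi_1(F(u)),\qquad X(u)=\phi_2(u),\qquad W(u)=(Y(u),X(u)).
\]
With $r_1,r_2$ as in~\eqref{eq:bulk}, call the first $r_1$ bits of $Y$ and the first $r_2$ bits of $X$ the two \emph{bulks}. Call every other position of $W$ a \emph{tail position}. The number $q$ of tail positions satisfies
\[
1\le q\le2w+6\kappa\le3\bar Rg.
\]

Call $u\in\Omega$ \emph{isolated} if no other element of $F(\Omega)$ collides with $F(u)$ under $\phi_1$, and no other element of $\Omega\cap F^{-1}(F(u))$ collides with $u$ under $\phi_2$. A fixed $u\in\Omega$ fails to be isolated with probability at most $2\cdot2^{-\kappa}$. By Corollary~\ref{cor:bulk}, the following three quantities have expected sum at most $\delta:=2\xi+4\cdot2^{-\kappa}$:
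\begin{itemize}
\item the distance of the bulk of $Y(U)$ from uniform;
\item the distance of the bulk of $X(U)$ from uniform, given $F(U)$;
\item the probability that $U$ is in $\Omega$ but is not isolated.
\end{itemize}
Fix $\phi_1,\phi_2$ for which each is at most $\delta$, and let $\Omega_0$ be the set of isolated points.

Write $W=W(U)$, and set
\[
\gamma=\frac1{10qS},\qquad\theta=\frac g{4q}\ge\frac1{12\bar R},\qquad t=\lceil1000\bar R^2\log(1/\gamma)\rceil=O(R^2\log S).
\]
Let $M=\poly(S)$ be sufficiently large, with $M\ge10qtS$. For each tail position $j$, apply Lemma~\ref{lem:sim} to $(W_{<j},W_j)$. We obtain a predictor $p_j$ and a simulated bit $W_j'$. Define
\[
e_j=\HSh(W_j'|W_{<j}),\qquad\Gamma=r_1+r_2+\sum_{j\text{ tail}}e_j.
\]

\paragraph{Case 1: $\Gamma\ge n+g$.}
We construct a generator, following~\cite{HRV}. Its seed consists of $u_1,\dots,u_t\in\zo^n$ and a hash function $H:\zo^t\to\zo^t$. Form the matrix with rows $W(u_1),\dots,W(u_t)$. The generator outputs $H$ and then scans the columns from left to right. It outputs bulk columns unchanged. For a tail column $j$, it applies $H$ to the column and outputs the first
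\[
m_j=\lfloor t(e_j-\theta)-2\log(1/\gamma)\rfloor_+
\]
bits. Apart from $H$, the number of output bits is at least
\[
t\Gamma-q\big(t\theta+3\log(1/\gamma)\big)\ge t(n+g)-\frac{tg}4-9\bar Rg\log(1/\gamma)>tn.
\]
So the output is longer than the seed. The seed length is $O(tn)$ and the size is $\poly(T)$. Note that the generator does not evaluate the predictors.

To prove security, treat each bulk as one output block and each hashed tail column as one output block. Replace the blocks by uniform strings, from last to first. At each step, the earlier blocks can be computed in size $\poly(n)$ from $H$ and the preceding columns. Since $Y$ is a function of $F(U)$, replacing a bulk costs at most $t\delta$ in statistical distance.

For a tail column $j$, first replace its $t$ entries by simulated bits, one row at a time. The other rows and all other randomness can be fixed by averaging. So this changes the acceptance probability of a size-$S$ circuit by at most $t/M$.

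Now let $V_i$ be the prefix of row $i$, let $B_i$ be its simulated bit, and put $I_i=-\log p_j(B_i|V_i)$. The $I_i$ are independent and nonnegative, with mean $e_j$ and second moment at most $2\max_{0<x\le1}x\log^2x<3$. The exponential moment method, with $\exp(-x)\le1-x+x^2/2$ for $x\ge0$, gives
\[
\Pr\Big[\sum_iI_i<t(e_j-\theta)\Big]\le\exp(-t\theta^2/6)\le\exp\big(-t/(864\bar R^2)\big)\le\gamma.
\]
Outside this event, the simulated column has probability at most $2^{-t(e_j-\theta)}$ given the prefixes. By Lemma~\ref{lem:lhl}, its $m_j$-bit hash is within $2\gamma$ of uniform, given $H$ and the prefixes.

The total advantage is at most $2t\delta+q(t/M+2\gamma)\le1/S$, by~\eqref{eq:small}. This is the first outcome.

\paragraph{Case 2: $\Gamma<n+g$.}
Set $p_j=1/2$ at the bulk positions. Multiplying the predicted probabilities over the positions of $Y$ defines a probability distribution $P_1(y)$. Doing the same over the positions of $X$ defines a probability distribution $P_2(x|y)$ for each $y$. Consider the nonnegative integers
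\[
\ell_1(u)=\lceil-\log P_1(Y(u))\rceil,\qquad\ell_2(u)=\lceil-\log P_2(X(u)|Y(u))\rceil.
\]
They can be computed exactly in size $\poly(S)$. By the second item of Lemma~\ref{lem:sim},
\[
\E[\ell_1(U)+\ell_2(U)]\le\Gamma+q/M+2\le n+g+3.
\]
By Markov's inequality, $\ell_1(U)+\ell_2(U)\le n+g+3$ with probability at least $1/(n+g+4)$. Hence there are integers $a',b'\ge0$ with $a'+b'\le n+g+3$ such that
\[
\cX=\{u:\ell_1(u)=a',\ \ell_2(u)=b'\}
\]
has density at least $(n+g+4)^{-3}$.

Distinct elements of $F(\Omega_0\cap\cX)$ have distinct values of $Y$, each with $P_1$-probability at least $2^{-a'}$. So there are at most $2^{a'}$ of them. The points of $\Omega_0\cap\cX$ in one fiber of $F$ share a value $y$ of $Y$. They have distinct values of $X$, each with $P_2(\cdot|y)$-probability at least $2^{-b'}$. So there are at most $2^{b'}$ of them.

Apply Lemma~\ref{lem:restrict} to $\cX$ and the pair $(F,\Omega_0)$, which is $h$-hard and has defect at most $\xi+\delta$. The new pair has width at most $g+O(\log S)\le2g$. By~\eqref{eq:g} and~\eqref{eq:small}, it satisfies all the requirements of the second outcome. \qed

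\subsection{Proof via the Randomized Iterate}\label{sec:B}

Now assume that $\log T\ge cR\log n$. We prove Lemma~\ref{lem:gof} with seed length $O(nR^2\log S/\log T)$.

The randomized iterate is due to Goldreich, Krawczyk, and Luby~\cite{GKL}. Its analysis through collisions and the heaviest step comes from Haitner, Harnik, and Reingold~\cite{HHR}. Yu, Gu, Li, and Weng~\cite{YGLW} iterate long enough to reach the heaviest images of a weakly regular function. Our function need not have such a top level, so we first find an approximate one.

\paragraph{Choosing the number of steps.}
Let $Q=T^{1/\bar R}\ge n^{c/6}$, and define
\[
P(d)=\Pr[U\in\Omega,\ \mu(F(U))\ge2^{-d}].
\]
Since $|F(\Omega)|\le2^a$, we have $P(a+2)\ge1-\xi-1/4\ge1/2$. Since $\mu\le2^{b-n}=2^{w-a}$, we have $P(d)=0$ for $d<a-w$.

Put $d_j=a+2-jg$. Then $P(d_{\bar R+1})=0$, so there is a first $j\in\{0,\dots,\bar R\}$ with $P(d_{j+1})\le P(d_j)/Q$. Let $d=d_j$. By minimality of $j$, we have $P(d)\ge Q^{-j}/2\ge1/(2T)$. In particular, $0\le d\le a+2$. Setting $N=\lceil\kappa/P(d)\rceil$ gives
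\begin{equation}\label{eq:N}
N\le4\kappa T\le2^\kappa,\qquad(1-P(d))^N\le2^{-\kappa},\qquad N\cdot P(d-g)\le2\kappa/Q.
\end{equation}

\paragraph{The iterate.}
Choose random hash functions $\pi_1,\dots,\pi_{N-1}:\zo^{2n}\to\zo^n$. The \emph{trajectory} of $u$ is given by
\[
x_1=u,\qquad y_i=F(x_i),\qquad x_{i+1}=\pi_i(y_i).
\]
Put $F^*(u)=y_N$ and $\nu(u)=\max_i\mu(y_i)$. Let $\Omega_1$ be the set of $u$ for which every $x_i$ lies in $\Omega$. Let $\Omega^*$ be the set of $u\in\Omega_1$ such that
\begin{equation}\label{eq:star}
\nu(u)\ge2^{-d}\qquad\text{and}\qquad\Pr[U\in\Omega_1,\ F^*(U)=F^*(u)]\le2^\kappa N\nu(u),
\end{equation}
where the probability is over $U$ alone. Call $u\in\Omega_1$ \emph{heavy} if $\nu(u)\ge2^{g-d}$. Write $\mu^*(z)=\Pr[U\in\Omega^*,F^*(U)=z]$. By definition,
\begin{equation}\label{eq:mustar}
\mu^*(F^*(u))\le2^\kappa N\nu(u)\qquad\text{for all }u\in\Omega^*.
\end{equation}

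\begin{claim}\label{claim:iterate}
We can fix $\pi_1,\dots,\pi_{N-1}$ so that:
\begin{enumerate}
\item $(F^*,\Omega^*)$ has size $\poly(T)$ and defect $\xi^*\le3(N\xi+2\cdot2^{-\kappa})$;
\item $U$ is heavy with probability $\rho\le6\kappa/Q$;
\item $|F^*(\Omega^*)|\le N2^d$;
\item $(F^*,\Omega^*)$ is $(2^{-\kappa}h/\poly(T))$-hard.
\end{enumerate}
\end{claim}
\begin{proof}
The size bound follows from $N\le4T^2$. When $u$ and the $\pi_i$ are random, $x_1,\dots,x_N$ are independent and uniform. So $u\notin\Omega_1$ with probability at most $N\xi$. By~\eqref{eq:N}, the probability that $u\in\Omega_1$ and $\nu(u)<2^{-d}$ is at most $2^{-\kappa}$. Also by~\eqref{eq:N}, $u$ is heavy with probability at most $2\kappa/Q$.

For the second condition in~\eqref{eq:star}, condition on the trajectory of $u$. This fixes the single value $\pi_i(y_i)$ of each $\pi_i$, and leaves the $\pi_i$ independent. Let $(x_i',y_i')$ be the trajectory of an independent uniform input. Then $x_1'$ is uniform. If the two trajectories have different images at all steps before $i$, pairwise independence makes $x_i'$ uniform as well. Thus the probability that they first share an image at step $i$, with $x_i'\in\Omega$, is at most $\mu(y_i)$.

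Summing over $i$, the probability in~\eqref{eq:star} has conditional expectation at most $N\nu(u)$. By Markov's inequality, the second condition fails with probability at most $2^{-\kappa}$. So the expected defect is at most $N\xi+2\cdot2^{-\kappa}$. Two more applications of Markov's inequality give a choice of the $\pi_i$ satisfying the first two items.

The last two items hold for every choice. For $u\in\Omega^*$, let $i(u)$ be a step attaining $\nu(u)$, and let $y(u)$ be the image at that step. The two values $i(u)$ and $y(u)$ determine $F^*(u)$. At most $2^d$ strings $y$ have $\mu(y)\ge2^{-d}$, which proves the third item.

Given an attack $A$ on $(F^*,\Omega^*)$, define an attack $A'$ on $(F,\Omega)$ as follows. On input $y$, it picks a uniform $i\in\{1,\dots,N\}$, sets $y_i=y$, and runs the iterate forward to $y_N$. It then outputs the point $x_i$ on the trajectory of $A(y_N)$. This adds $\poly(T)$ to the size.

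For $u\in\Omega^*$, the attack succeeds whenever $y=y(u)$, $i=i(u)$, and $A$ outputs $u$. These events are disjoint for different $u$. By~\eqref{eq:mustar}, the success of $A'$ is at least
\[
\frac1N\sum_{u\in\Omega^*}\nu(u)\Pr[A(F^*(u))=u]\ \ge\ \frac1{2^\kappa N^2}\sum_{u\in\Omega^*}\mu^*(F^*(u))\Pr[A(F^*(u))=u].
\]
By~\eqref{eq:success}, the last sum is the success of $A$.
\end{proof}

Fix the $\pi_i$ as in the claim, and set
\[
r=n-d+5g,\qquad t=\left\lceil\frac{2\bar R^2\log(10S)}{\log T}\right\rceil.
\]
Note that $1\le r=O(n)$. Let $H:\zo^n\to\zo^r$ be a random hash function. Let $M=\poly(S)$ be sufficiently large, with $M\ge10tS$. We ask whether
\begin{equation}\label{eq:test}
(F^*(U),H,H(U))\quad\text{and}\quad(F^*(U),H,U_r)\quad\text{are $M$-indistinguishable.}
\end{equation}

\paragraph{Case 1: \eqref{eq:test} holds.}
The seed consists of $u_1,\dots,u_t\in\zo^n$, independent copies $H_1,\dots,H_t$ of $H$, and a hash function $H_0$ from $2nt$ bits to $t(d-4g)_+$ bits. The generator outputs all the hash functions, followed by
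\[
H_0\big(F^*(u_1),\dots,F^*(u_t)\big),\quad H_1(u_1),\ \dots,\ H_t(u_t).
\]
These strings have total length at least $t(d-4g+r)=t(n+g)>tn$. The seed length is $O(tn)$ and the size is $\poly(T)$.

By~\eqref{eq:test} and a hybrid argument, we can replace every $H_i(u_i)$ by a uniform string at a cost of $t/M$ against circuits of size $S$. It remains to treat the output of $H_0$.

Let $\cE$ be the event that all the $u_i$ lie in $\Omega^*$ and at most $t/\bar R$ of them are heavy. We have $3\bar R\rho\le108n^2/Q\le Q^{-1/2}$ for large $c$. The Chernoff bound and~\eqref{eq:small} give
\[
\Pr[\neg\cE]\le t\xi^*+(3\bar R\rho)^{t/\bar R}\le t\xi^*+T^{-t/(2\bar R^2)}\le\frac1{5S}.
\]
If $u\in\Omega^*$ is not heavy, then $\nu(u)\le2^{g-d}$. Every $u$ satisfies $\nu(u)\le2^{w-a}\le2^w\cdot2^{g-d}$, because $d\le a+2$. So, by~\eqref{eq:mustar}, every tuple $(u_1,\dots,u_t)$ in $\cE$ satisfies
\[
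\prod_i\mu^*(F^*(u_i))\le2^{2\kappa t}\cdot2^{(g-d)t}\cdot2^{wt/\bar R}\le2^{-t(d-3g)}.
\]
Hence every tuple of images occurs together with $\cE$ with probability at most $2^{-t(d-3g)}$. By Lemma~\ref{lem:lhl}, the output of $H_0$ is within $1/(5S)+2^{-tg/2}$ of uniform, given the hash functions. The total advantage is less than $1/S$. This is the first outcome.

\paragraph{Case 2: \eqref{eq:test} fails.}
Let $D$ be a distinguisher of size at most $M$, and define
\[
\adv(u)=\Pr[D(F^*(u),H,H(u))=1]-\Pr[D(F^*(u),H,U_r)=1].
\]
After negating $D$ if necessary, $\E[\adv(U)]\ge1/M$. So $\adv(U)\ge1/(2M)$ with probability at least $1/(2M)$.

By Hoeffding's inequality and a union bound, there is a fixed list of $O(nM^2)$ samples of $(H,U_r)$ on which the empirical value of $\adv(u)$ is within $1/(8M)$ of the true value for every $u$. Let $\cX$ be the set of $u$ whose empirical value is at least $3/(8M)$. Then $\cX$ has density at least $1/(2M)$ and a membership circuit of size $\poly(S)$. Every $u\in\cX$ has $\adv(u)\ge1/(4M)$. Applying Corollary~\ref{cor:list} to the test $D(z,\cdot,\cdot)$ gives
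\[
|\cX\cap(F^*)^{-1}(z)|\le16M^22^r\qquad\text{for every }z.
\]

Apply Lemma~\ref{lem:restrict} to $(F^*,\Omega^*)$ and $\cX$. By Claim~\ref{claim:iterate}, the new pair has width at most
\[
(d+\log N)+r-n+O(\log S)=5g+O(\log S)\le6g.
\]
It has size $\poly(S)$, has defect at most $\poly(S)(\xi+2^{-\kappa})$, and is $(2^{-\kappa}h/\poly(S))$-hard. By~\eqref{eq:g} and~\eqref{eq:small}, this is the second outcome. The proof of Lemma~\ref{lem:gof} is complete. \qed

\section{Generators with Nearly Linear Seed Length}

\subsection{Pairs of Small Width}

So far we have only preserved hardness. We now use it, through the classical generator for functions of known regularity (see~\cite{HILL} and~\cite[Section 3.5]{Gol}). We check that this generator works for pairs.

\begin{lemma}\label{lem:end}
The following holds for every sufficiently large absolute constant $c$. Under the hypotheses of Lemma~\ref{lem:gof}, suppose that $h\ge2^{c(w+\kappa)}$. Then there is an $S$-secure generator of size at most $T^c$ and seed length $O(n)$.
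\end{lemma}
\begin{proof}
Let $H_1,H_2$ be as in Corollary~\ref{cor:bulk}, and let $H_3$ be a random hash function with $w+4\kappa+1$ output bits. On seed $(u,H_1,H_2,H_3)$, output the hash functions followed by
\[
H_1(F(u)),\quad H_2(u),\quad H_3(u).
\]
These three strings have total length at least $(2n-a-b-4\kappa)+(w+4\kappa+1)=n+1$. Since $w,\kappa\le n$, the seed length is $O(n)$ and the size is $\poly(T)$.

Put $Z=(F(U),H_2,H_2(U))$. Suppose that a circuit of size $S+\poly(n)$ distinguishes $H_3(U)$ from uniform, given $Z$ and $H_3$, with advantage at least $1/(2S)$. Let $\cE$ be the event that $U\in\Omega$ and $\mu(F(U))\ge2^{-a-\kappa}$. It fails with probability at most $\xi+2^{-\kappa}\le1/(10S)$. So the advantage conditioned on $\cE$ is at least $1/(4S)$.

Apply Lemma~\ref{lem:gl} to the conditional distribution. We get a circuit of size $2^{O(w+\kappa)}$ that computes $U$ from $Z$ with conditional probability $2^{-O(w+\kappa)}$. By sampling $H_2$ and guessing the $r_2\le n-a$ bits of $H_2(U)$, we get a circuit $A$ of size $2^{O(w+\kappa)}$ with
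\[
\Pr[\cE,\ A(F(U))=U]\ge2^{a-n}\cdot2^{-O(w+\kappa)}.
\]
By~\eqref{eq:success}, the success of $A$ is at least
\[
2^{-a-\kappa}\cdot2^n\cdot\Pr[\cE,\ A(F(U))=U]\ge2^{-O(w+\kappa)}.
\]
For large $c$, this contradicts $h$-hardness.

We can therefore replace $H_3(U)$ by a uniform string at a cost of $1/(2S)$. By Corollary~\ref{cor:bulk}, we can next replace $H_2(U)$, and then $H_1(F(U))$, at a cost of $1/(10S)$ each.
\end{proof}

\subsection{Iterating the Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $c\ge2$ that is large enough for Lemmas~\ref{lem:gof} and~\ref{lem:end} and for the size bound on $F_0$ below. Define
\[
T_0=\lambda^c,\qquad S_i=T_i^{cC},\qquad T_{i+1}=S_i^c,\qquad\kappa=\lceil2\log T_{L+1}\rceil.
\]
Then $\kappa=O((c^2C)^{L+1}\log\lambda)$. So for a large enough absolute constant $c_0\ge c$,
\begin{equation}\label{eq:budget}
h_0:=\lambda^K/2\ \ge\ 2^{(2L+202c)\kappa}.
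\end{equation}
A circuit with constant output inverts $f$ with probability at least $2^{-n}$, so $\lambda^K\le2^n$. Hence $c\log S_i\le\kappa\le n$ for all $i\le L$.

By pairwise independence and a union bound, some hash function $\phi$ with $2n$ output bits is injective on the image of $f$. Let $F_0=\phi\circ f$ and $\Omega_0=\zo^n$. This pair has size $\poly(\lambda)\le T_0$, width at most $n$, and defect $0$. It is $h_0$-hard, because composing an inverter for $F_0$ with $\phi$ gives an inverter for $f$.

We maintain a $(2^{-2\kappa i}h_0)$-hard pair $(F_i,\Omega_i)$ with
\[
\text{size}\le T_i,\qquad\text{width}\le n/R^i+200\kappa,\qquad\text{defect}\le T_i^2\,2^{-\kappa}.
\]
For $i\le L$, this defect is at most $T_L^2/T_{L+1}^2\le1/T_{L+1}\le S_i^{-c}$. So both lemmas may be used with size bound $T_i$ and security $S_i$.

For $i=0,\dots,L-1$, apply Lemma~\ref{lem:gof}, and stop if it gives a generator. Otherwise it gives the next pair. The invariants are preserved because $R\ge2$ and $T_i^2+1\le T_{i+1}$.

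Suppose that we reach $i=L$. Since $n/R^L\le\log\lambda\le\kappa$, the width is at most $201\kappa$. By~\eqref{eq:budget}, the pair is $2^{202c\kappa}$-hard. Lemma~\ref{lem:end} then gives a generator with seed length $O(n)$.

In every case we obtain an $S_i$-secure generator of size at most $T:=T_i^c$, for some $i\le L$. We have $S_i=T^C$ and $\lambda\le T\le T_{L+1}\le\lambda^K$. It remains to bound the seed length when the generator comes from Lemma~\ref{lem:gof}. If $\log T_i\ge cR\log n$, it is
\[
O(nR^2\log S_i/\log T_i)=O(nCR^2).
\]
This case always applies when $\log\lambda\ge c_0R\log n$. Otherwise, the seed length is $O(nR^2\cdot C\log T_i)=O(nCR^3\log n)$.
\end{proof}

\subsection{Choosing the Parameters}

We may assume that $C$ is an integer and that $\eps\le1$.

\begin{proof}[Proof of Theorem~\ref{thm:near}]
Apply Theorem~\ref{thm:main} with $R=\lceil n^{\eps/4}\rceil$ and $L=\lceil4/\eps\rceil$. Then $K$ depends only on $\eps$ and $C$. The seed length is $O(Cn^{1+3\eps/4}\log n)$, which is at most $Kn^{1+\eps}$ after enlarging $K$.
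\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For the first item, choose a constant integer $R\ge2$ with $\log(c_0C)/\log R\le(\alpha-\beta)/2$. Take $\lambda=\lceil2^{n^\beta}\rceil$ and $L=\lceil\log n/\log R\rceil$. Then $K\le(c_0C)^2n^{(\alpha-\beta)/2}$, so $\lambda^K\le2^{n^\alpha}$ for large $n$.

For the second item, take $L=1$, so that $K=(c_0C)^2$. Let $\beta=\alpha/(2K)$, $R=\lceil1/\beta\rceil$, and $\lambda=\lceil2^{\beta n}\rceil$. Then $R\ge n/\log\lambda$, and $\lambda^K\le2^{\alpha n}$ for large $n$.

In both cases $R$ is constant and $\log\lambda\ge c_0R\log n$ for large $n$. Theorem~\ref{thm:main} gives seed length $O(nCR^2)$, which is linear in $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:asym}]
Let the functions have size at most $\lambda^d$ for a constant integer $d\ge1$. Their security forces $n(\lambda)\to\infty$. Let $K_j$ be the constant of Theorem~\ref{thm:near} for $\eps=1/j$ and $C=j$. Choose $j=j(\lambda)\to\infty$ so slowly that, for all large $\lambda$, the function is $\lambda^{dK_j}$-one-way, $K_j\le n(\lambda)^{1/j}$, and $dK_j\le k(\lambda)$.

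Theorem~\ref{thm:near}, with size bound $\lambda^d$, gives an integer $T(\lambda)\in[\lambda,\lambda^{k(\lambda)}]$ and a generator with size at most $T(\lambda)$, security $T(\lambda)^j$, and seed length at most $n(\lambda)^{1+2/j}$. Let $\Lambda$ be the set of values $T(\lambda)$. For each $\lambda'\in\Lambda$, choose some $\lambda$ with $T(\lambda)=\lambda'$ and use its generator. We have $n(\lambda)\le n(\lambda')$, and $j(\lambda)\to\infty$ as $\lambda'\to\infty$. This proves the corollary.
\end{proof}

\end{document}
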